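\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\d}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\e}{\mathsf e}
\newcommand{\bb}{\mathfrak b}
\newcommand{\uX}{\underline X}
\newcommand{\tX}{\widetilde X}

\title{Phase coexistence and uniqueness of the invariant measure\\
for stochastic PDEs with degenerate multiplicative noise\\ in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

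\begin{document}
\maketitle

\begin{abstract}
We determine when the invariant measure is unique for weakly forced stochastic Allen--Cahn equations on $\R^d$, $d\ge2$, with a singular double-well potential and degenerate multiplicative noise. Let $\eps$ be the intensity of the noise and $\lambda$ an external field. We find explicit numbers $h_-\le h_+$ such that, up to an error $o(\eps^2)$ in $\lambda$, there are at least two invariant measures if $\eps^2h_-<\lambda<\eps^2h_+$, and exactly one, exponentially mixing, otherwise. For Flory--Huggins potentials with unequal chain lengths and a generic noise covariance we show that $h_-<h_+$. The equation then has a phase transition, although there is neither an absorbing state nor a Gibbs description. The two phases coexist on a whole interval of fields, in contrast with the Gibbs phase rule. The cause is the noise itself, which gives planar fronts a velocity whose sign depends on their orientation.
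\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
On a bounded domain, a stochastic reaction-diffusion equation usually forgets its initial datum. Sooner or later the noise carries the whole system over any potential barrier, and the invariant measure is unique. Thermodynamics asks what is left of this in infinite volume, where uniqueness means absence of a phase transition and non-uniqueness means coexistence of phases. For reversible dynamics the question can be passed on to equilibrium statistical mechanics. For the coloured, multiplicative noises of phase-field modelling there is no formula for the invariant measures, and the answer has to come from the dynamics.

\subsection{State of the art and open problems}
In finite volume, uniqueness has been obtained through the strong Feller property \cite{PZ}, its asymptotic version \cite{HM,LXZ}, and order preservation \cite{BS}. Our starting point is the work of Scarpa and Zanella \cite{SZ}. They consider a convex singular potential and a noise that vanishes at the potential barriers. On a bounded interval they prove the strong Feller property, irreducibility and uniqueness of the invariant measure, with no strong dissipativity assumption.

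On the whole space these tools are lost. The strong Feller property fails already for additive noise on the line \cite{SZZ}. Uniqueness is known under dissipativity conditions, see e.g.\ \cite{AM}, and at high temperature for reversible models \cite{BDW,DHYZ}. The proofs of non-uniqueness that we know use reversibility with respect to Gibbs measures, as in \cite{GJS}, or an absorbing state, as in \cite{MT,KKMS}. Neither is available for double-well versions of the equations of \cite{SZ}. We are not aware of an earlier proof of a phase transition for a stochastic reaction-diffusion equation that has neither structure.

For cellular automata there is a third mechanism, due to Toom \cite{Toom}: a phase is stable if finite islands of the other one are eroded in linear time. See also \cite{BrG,SST}. Bennett and Grinstein \cite{BG} observed that this allows coexistence on open sets of parameters. The link with orientation-dependent interface velocities has been explored in the physics literature \cite{MST,LGE}. In those models the anisotropy is built into the update rule or the drift. Here the drift is an isotropic gradient flow, which erodes no large island in linear time.

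\subsection{Presentation of the model}
We study, on $\R^d$ with $d\ge2$, the equation
\begin{equation}\label{eq}
\d X-\Delta X\,\d t+\Psi'(X)\,\d t=\lambda\,\d t+\eps\,g(X)\,\d W .
\end{equation}
The unknown $X\in[-1,1]$ is a difference of concentrations, $\lambda\in\R$ is an external field, and $W$ is a spatially homogeneous Wiener process with covariance $q$. The potential has two wells $u_-<u_+$ of equal depth, and $\Psi'$ diverges at $\pm1$, where $g$ vanishes. The main example is the Flory--Huggins potential
\begin{equation}\label{FH}
\Psi(u)=a_-(1+u)\ln(1+u)+a_+(1-u)\ln(1-u)-\tfrac\chi2u^2-\ell(u),
\end{equation}
together with the coefficient $g(u)=(1-u^2)^{\alpha/2}$ of \cite{SZ}, $\alpha\in\{2,4,\dots\}$. The numbers $a_\pm>0$ are the inverse chain lengths of the two components, $\chi$ is their repulsion, and the affine function $\ell$ puts both wells at height zero.

\subsection{Heuristic idea}
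If $\eps=\lambda=0$, a planar front between the wells does not move. The noise shakes the front, and the nonlinearity turns these fluctuations into a mean force $\eps^2\Gamma(n)$, where $n$ is the normal. The front then moves with a velocity proportional to $\lambda(u_+-u_-)+\eps^2\Gamma(n)$.

If this number is positive for every $n$, a large droplet of $u_+$ grows, and $u_+$ takes over as soon as one is nucleated. Suppose instead that it is positive for some $n_1$ and negative for some $n_2$. An island of $u_-$ is then crushed between two fronts with normals $\pm n_1$. An island of $u_+$ is crushed between two fronts with normals $\pm n_2$. Both phases are stable.

\subsection{Main results and technical strategy}
Theorems~\ref{th:coex} and~\ref{th:uniq} prove the two halves of this picture. Theorem~\ref{th:aniso} shows that $\Gamma$ does depend on $n$ for a generic covariance.

The main difficulty is that the force has order $\eps^2$, whereas the fluctuations have order $\eps$ and are not damped along the translation mode. We construct a random front that solves the equation up to a pointwise error $o(\eps^2)$, uniformly in time. To do so we add a small artificial damping to the translation mode. Averaging along the front makes the resulting error negligible, and this is where $d\ge2$ enters. We then turn the random front into an exact subsolution, whose existence is a local property of the noise path. Comparison with Toom's automata gives coexistence. Comparison with oriented percolation and a Feynman--Kac formula give uniqueness.

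Several ingredients are borrowed. Noise-induced corrections to front speeds, and the splitting into a phase and an orthogonal part, are familiar from \cite{Arm,HH}. The deterministic part of our subsolution is that of Fife and McLeod \cite{FM}. The pathwise change of variables is that of Doss and Sussmann, used for stochastic PDEs in \cite{LS}. The block constructions follow the pattern of \cite{Dur,BrG}.

\subsection{Structure of the paper}
Section~\ref{sec:main} contains the setting and the statements. Well-posedness and a pathwise comparison principle are in Section~\ref{sec:wp}. The random front is built in Section~\ref{sec:exp} and the subsolution in Section~\ref{sec:front}. The three main theorems are proved in Sections~\ref{sec:coex}, \ref{sec:uniq} and~\ref{sec:aniso}.

\section{Setting and main results}\label{sec:main}

\subsection{Notation}
We write $B_\varrho$ for the closed ball of radius $\varrho$ centred at $0$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. A quantity is $O(\eps^\infty)$ if it is $O(\eps^p)$ for every $p$. For a random field $F$, with real or Hilbert values, $F=\OO(a)$ means that
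\[
\sup_{t,x}\|\partial_x^\alpha F(t,x)\|_{L^p(\Omega)}\le C_{\alpha,p}\,a\qquad\text{for all multi-indices $\alpha$ and all $p<\infty$,}
\]
with constants independent of $\eps$.

\subsection{Functional and probabilistic setting}
We assume $d\ge2$ and the following.
\begin{enumerate}[label=(A\arabic*)]
\item $\Psi\in C([-1,1])\cap C^\infty(-1,1)$. The function $f:=-\Psi'$ has exactly three zeros $u_-<u_0<u_+$, and $\Psi(u_\pm)=0$. Moreover $f(u)\to\mp\infty$ as $u\to\pm1$, $(1-u^2)^2f'(u)$ is bounded, and for some $c_*,\delta_*>0$
\[
f'\le-c_*\quad\text{on }(-1,u_-+\delta_*]\cup[u_+-\delta_*,1).
\]
We set $L:=\sup f'\in(0,\infty)$.
\item $g\in C_c^\infty(\R)$, $g>0$ on $(-1,1)$ and $g(\pm1)=0$.
\item $q\in C_c^\infty(\R^d)$ is real and not zero, and $q(x)=\int e^{ip\cdot x}\hat q(p)\,\d p$ with $\hat q\ge0$.
\end{enumerate}
The noise is the centred Gaussian field with $\E\,W(t,x)W(t',x')=(t\wedge t')q(x-x')$, extended to negative times with independent increments. We write $W(t,x)=(\e_x,B(t))_{\mathcal U}$, where $B$ is a cylindrical Wiener process on $\mathcal U=L^2(\R^d)$ and the $\e_x$ are the translates of one function. Then $(\e_x,\e_{x'})_{\mathcal U}=q(x-x')$, and $x\mapsto\e_x$ is smooth with bounded derivatives.

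Let $\varpi=e^{-\langle x\rangle}$, $H=L^2(\R^d,\varpi\,\d x)$ and $V=H^1(\R^d,\varpi\,\d x)$. The state space is $\mathcal X=\{v\in H:|v|\le1\}$, with the metric of $H$.

\subsection{Operators}
Let $U$ be an increasing solution of $U''+f(U)=0$ with $U(\pm\infty)=u_\pm$. Then $(U')^2=2\Psi(U)$, and the derivatives of $U$ decay exponentially. For bounded $F:\R\to\mathbb C$ put
\[
A=\partial_\xi^2+f'(U),\qquad \Pi F=\|U'\|_{L^2}^{-2}\int_\R F\,U'\,\d\xi,\qquad \Pi^\perp F=F-(\Pi F)U',\qquad G=g(U).
\]
The eigenvalue $0$ of $A$ is simple, with eigenfunction $U'$, and the rest of the spectrum is negative and bounded away from $0$ \cite[\S5.4]{Henry}. By parabolic regularity there is $c>0$ with
\begin{equation}\label{gap}
\|e^{tA}\Pi^\perp F\|_{C_b^j}\le C_je^{-ct}\|F\|_{C_b^j},\qquad t\ge0,\ j\ge0 .
\end{equation}
Testing $AU''=-f''(U)(U')^2$ with $U'$ gives $\int f''(U)(U')^3=0$. Therefore
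\begin{equation}\label{quad}
\Big|\int_\R f''(U)U'\,|e^{tA}F|^2\,\d\xi\Big|\le Ce^{-ct}\|F\|_\infty^2 .
\end{equation}
So the function
\begin{equation}\label{gamma}
\gamma(a,b)=\frac12\int_0^\infty e^{-2b^2t}\int_\R f''(U)U'\,\big|e^{tA}(Ge^{ia\xi})\big|^2\,\d\xi\,\d t
\end{equation}
is bounded, continuous and even in $a$. For unit vectors $n$ we define
\begin{equation}\label{Gamma}
\Gamma(n)=\int_{\R^d}\gamma\big(p\cdot n,\,|p-(p\cdot n)n|\big)\,\hat q(p)\,\d p,\qquad
h_-=-\frac{\max\Gamma}{u_+-u_-},\qquad h_+=-\frac{\min\Gamma}{u_+-u_-}.
\end{equation}
Note that $\Gamma(-n)=\Gamma(n)$.

\subsection{Main results}
\begin{defin}
A solution of \eqref{eq} is a predictable process $X$ which belongs, for every $T$, to $L^2(\Omega;C([0,T];H)\cap L^2(0,T;V))$, satisfies $|X|<1$ almost everywhere and $f(X)\in L^2(\Omega\times(0,T);H)$, and solves \eqref{eq} in the sense of distributions.
\end{defin}

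\begin{prop}[Well-posedness]\label{pr:wp}
For every datum in $\mathcal X$ there is a unique solution. The solutions preserve the order of the data and define a Feller semigroup on $\mathcal X$. Let $X^\pm$ be the solutions with data $\pm1$. As $t\to\infty$, the laws of $X^\pm(t)$ converge monotonically to invariant measures $\mu^\pm$, which are also invariant under translations.
\end{prop}

\begin{thm}[Phase coexistence]\label{th:coex}
For every $\eta>0$ there is $\eps_0>0$ such that, if $0<\eps<\eps_0$ and
\[
h_-+\eta\le\lambda/\eps^2\le h_+-\eta,
\]
then $\mu^+\ne\mu^-$. More precisely,
\[
\mu^+\big(v\ge u_+-\eta\text{ on }B_1\big)\ge1-\eta,\qquad \mu^-\big(v\le u_-+\eta\text{ on }B_1\big)\ge1-\eta .
\]
\end{thm}

\begin{thm}[Uniqueness of the invariant measure]\label{th:uniq}
For every $\eta>0$ there is $\eps_0>0$ such that, if $0<\eps<\eps_0$ and
\[
\lambda/\eps^2\ge h_++\eta\qquad\text{or}\qquad\lambda/\eps^2\le h_--\eta,
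\]
then \eqref{eq} has exactly one invariant measure. Moreover, there are $C_\eps,c_\eps>0$ such that any two solutions driven by the same noise satisfy $\E\|X^1(t)-X^2(t)\|_H^2\le C_\eps e^{-c_\eps t}$.
\end{thm}

Whether the window $(h_-,h_+)$ can be non-empty is tested by the number
\begin{equation}\label{Acal}
\mathcal A=\int_{u_-}^{u_+}\Psi'''\,\Big[g g'\,\Psi'+2\big(gg''-(g')^2\big)\Psi\Big]\,\d u .
\end{equation}

\begin{thm}[Anisotropy]\label{th:aniso}
Suppose $\mathcal A\ne0$. Then $h_-<h_+$ for the covariance $q(x)\cos(Nx_1)$, for every $q$ as in {\rm(A3)} and all large $N$. The covariances with $h_-<h_+$ form an open and dense subset of those satisfying {\rm(A3)}, for the norm $\|\hat q\|_{L^1}$.
\end{thm}

\begin{remark}
If $q$ is radial, then $h_-=h_+$. If $\Psi$ and $g$ are even, then $h_\pm=0$. In these cases Theorem~\ref{th:uniq} gives uniqueness for all fields outside an interval of length $o(\eps^2)$. We do not decide what happens inside that interval, nor in general at distance $o(\eps^2)$ from $\eps^2h_\pm$. In particular, the phase transition of the symmetric model at $\lambda=0$ is not proved here.
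\end{remark}

\subsection{Consequences for Flory--Huggins mixtures}
Let $S(u)=a_-(1+u)\ln(1+u)+a_+(1-u)\ln(1-u)$. The strictly convex function $S''$ has a unique minimum point $u_c$. The potential \eqref{FH} has two wells for $\chi>\chi_c:=S''(u_c)$.

\begin{cor}\label{cor:FH}
Let $\Psi$ be given by \eqref{FH} with $a_+\ne a_-$, and let $g=(1-u^2)^{\alpha/2}$ on $[-1,1]$ with $\alpha\in\{2,4,\dots\}$. Let $\chi>\chi_c$ lie outside a discrete set, which does not accumulate at $\chi_c$. Then, for an open and dense set of covariances and all small $\eps$, equation \eqref{eq} has two distinct invariant measures for every $\lambda$ in an interval of length $(h_+-h_--o(1))\eps^2>0$.
\end{cor}

\begin{proof}
Since $\Psi''$ is strictly convex, it has two zeros, and the common tangent construction gives a unique $\ell$ for which (A1) holds. By the implicit function theorem $u_\pm$ and $\ell$ are analytic in $\chi$, and hence so is $\mathcal A$. It is enough to show that $\mathcal A\ne0$ for $\chi$ near $\chi_c$.

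As $\chi\downarrow\chi_c$ we have $u_\pm\to u_c$, because the limiting potential is strictly convex. We can write $\Psi=(u-u_-)^2(u-u_+)^2k(u)$, where $k$ is a fourth divided difference of $S$. On $[u_-,u_+]$ the function $k$ has bounded derivatives and tends to $k_c=S''''(u_c)/24>0$. With $s=(u_+-u_-)/2$, rescaling \eqref{Acal} to $[-1,1]$ gives
\[
\mathcal A=96\,k_c^2\,(gg')(u_c)\,s^5\int_{-1}^1(v^4-v^2)\,\d v+o(s^5).
\]
Since $a_+\ne a_-$ we have $u_c\neq0$, so $g'(u_c)\ne0$. Theorems~\ref{th:coex} and~\ref{th:aniso} conclude.
\end{proof}

\section{Well-posedness}\label{sec:wp}

\subsection{The approximated equation}
Let $\pi_k$ be smooth and odd, with $0\le\pi_k'\le1$, $|\pi_k|\le1-1/k$, and $\pi_k(u)=u$ for $|u|\le1-2/k$. Set $f_k(u)=f(\pi_k(u))-c_*(u-\pi_k(u))$. For large $k$ the function $f_k$ has bounded derivatives, equals $f$ on a fixed neighbourhood of $[u_-,u_+]$, and satisfies
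\begin{equation}\label{fk}
f_k'\le L\ \text{ on }\R,\qquad f_k'\le-c_*\ \text{ on }\R\setminus(u_-+\delta_*,u_+-\delta_*).
\end{equation}
On $[-1,1]$ we also have $|f_k|\le|f|+C$ and $g^2|f_k'|\le C$. The equation
\begin{equation}\label{eqk}
\d X_k=\big(\Delta X_k+f_k(X_k)+\lambda\big)\d t+\eps g(X_k)\,\d W
\end{equation}
is well posed by the variational theory \cite{LR}. For two solutions of \eqref{eqk}, or of \eqref{eq}, It\^o's formula and the bound $f_k'\le L$, or $f'\le L$, give
\begin{equation}\label{pos}
\E\|(X^1-X^2)_+(t)\|_H^2\le e^{Ct}\,\E\|(X^1-X^2)_+(0)\|_H^2 .
\end{equation}
For large $k$ the constants $\pm1$ are a super- and a subsolution of \eqref{eqk}, and the same computation shows that $X_k$ stays in $\mathcal X$.

\subsection{Existence and uniqueness}
\begin{proof}[Proof of Proposition~\ref{pr:wp}]
Uniqueness, order preservation and the Feller property follow from \eqref{pos}. It\^o's formula for $\|X_k\|_H^2$ bounds $X_k$ in $L^2(\Omega\times(0,T);V)$. Next apply it to $\int\Psi_k(X_k)\varpi$, where $\Psi_k$ is a primitive of $-f_k$. The functions $\Psi_k$ and $g^2\Psi_k''$ are bounded on $[-1,1]$ uniformly in $k$, and $\Psi_k''\ge-L$. This bounds $f_k(X_k)$ in $L^2(\Omega\times(0,T);H)$.

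For $u,v\in[-1,1]$ we have
\[
(f_k(u)-f_l(v))(u-v)\le C|u-v|^2+C(k^{-1}+l^{-1})\big(1+|f_k(u)|+|f_l(v)|\big).
\]
By the inequalities of Burkholder and Gronwall, $(X_k)$ is Cauchy in $L^2(\Omega;C([0,T];H)\cap L^2(0,T;V))$. Let $X$ be its limit. The bound on $f_k(X_k)$ and Fatou's lemma give $|X|<1$ almost everywhere, and then $f_k(X_k)\rightharpoonup f(X)$. So $X$ is a solution.

The solution started from $1$ at time $-t$ and evaluated at time $0$ has the law of $X^+(t)$, and it decreases in $t$. It therefore converges in $H$. The law $\mu^+$ of the limit is invariant by the Feller property, and translation invariant by construction. The argument for $\mu^-$ is the same.
\end{proof}

\subsection{A pathwise comparison principle}
Let $\varphi_s$ be the flow of $g$, so that $\partial_s\varphi_s(u)=g(\varphi_s(u))=g(u)\varphi_s'(u)$. Let $\omega$ be a continuous function on a cylinder $[t_0,t_1]\times B_\varrho$. We call a function $Y$ \emph{regular for $\omega$} if $Y,\nabla Y,\nabla^2Y$ are continuous and $\varphi_{-\eps\omega}(Y)$ is $C^1$ in time. Its \emph{drift} $\bb[Y]$ is then defined by
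\begin{equation}\label{drift}
\partial_t\,\varphi_{-\eps\omega}(Y)=\varphi'_{-\eps\omega}(Y)\Big(\bb[Y]-\tfrac12\eps^2q(0)\,gg'(Y)\Big).
\end{equation}
These notions depend only on the time increments of $\omega$. Suppose that a random field $Y$ has two continuous spatial derivatives and that $\d Y=b\,\d t+\eps g(Y)\,\d W$ with $b$ continuous. It\^o's formula shows that $Y$ is almost surely regular for $W$, with $\bb[Y]=b$.

This applies to the solutions $X_k^\pm$ of \eqref{eqk} with data $\pm1$. Indeed, the coefficients are smooth with bounded derivatives. Differentiating the mild formulation bounds the moments of all spatial derivatives, and Kolmogorov's criterion makes them continuous.

Given $h\in\R$, a \emph{supersolution} is a regular $X\ge-1$ such that $\bb[X]\ge\Delta X+f_k(X)+\eps^2h$ for some large $k$. Thus $X_k^\pm$ are supersolutions whenever $\lambda\ge\eps^2h$.

\begin{lem}\label{lem:contact}
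Let $X$ be a supersolution and let $\uX$ be regular for the same path. Suppose that $\uX<X$ on the parabolic boundary, and that $\bb[\uX]<\Delta\uX+f_k(\uX)+\eps^2h$ wherever $\uX\ge-1$. Then $\uX<X$ on the cylinder.
\end{lem}
\begin{proof}
At a first contact point we have $\uX=X\ge-1$ and $\Delta\uX\le\Delta X$. Since $\varphi_s$ is increasing, \eqref{drift} gives $\bb[X]\le\bb[\uX]$ there. This contradicts the two differential inequalities.
\end{proof}

\section{Expansion around a planar front}\label{sec:exp}
Fix $h\in\R$ and a unit vector $n$, and write $x=\xi n+y$ with $y\perp n$. The operators $A$, $\Pi$, $\Pi^\perp$ act on $\xi$, and $\mathcal L=A+\Delta_y$. All constants are uniform in $n$. We set
\[
\nu=\eps^{3/2},\qquad M=\nu^{-1/4}=\eps^{-3/8}.
\]

\subsection{The correctors}
Let $\phi(t,y)$ and $w(t,x)$ be the stationary Gaussian solutions of
\[
\d\phi=(\Delta_y-\nu)\phi\,\d t+\Pi(G\e)\,\d B,\qquad \d w=\mathcal Lw\,\d t+\Pi^\perp(G\e)\,\d B,
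\]
given by stochastic convolutions over the whole past. With the constant $\varkappa=\|\Pi(G\e)\|_{\mathcal U}^2$, define
\begin{align*}
\mathcal Q&=h+f''(U)\big(U'\phi w+\tfrac12w^2\big)+U''\big(|\nabla\phi|^2-\tfrac12\varkappa\big),\qquad \bar c=\E\,\Pi\mathcal Q,\\
\mathcal N&=g'(U)(U'\phi+w)\,\e-U''\phi\,\Pi(G\e).
\end{align*}
Since $\Pi U''=0$, the last term of $\mathcal Q$ does not contribute to $\Pi\mathcal Q$. Let $\psi(t,y)$ and $z(t,x)$ be the stationary solutions, again given by convolutions, of
\[
\d\psi=\big[(\Delta_y-\nu)\psi+\Pi\mathcal Q-\bar c\big]\d t+\Pi\mathcal N\,\d B,\qquad
\d z=\big[\mathcal Lz+\Pi^\perp\mathcal Q\big]\d t+\Pi^\perp\mathcal N\,\d B .
\]

\subsection{Uniform estimates}
\begin{lem}\label{lem:est}
We have $w,\nabla\phi=\OO(1)$, $\ \phi,z,\mathcal Q,\mathcal N=\OO(M)$, and $\psi=\OO(M^2)$.
\end{lem}
\begin{proof}
\emph{Step 1.} By \eqref{gap}, $e^{t\mathcal L}\Pi^\perp$ has norm at most $C_je^{-ct}$ on $C_b^j(\R^d)$. Testing with linear functionals extends this to functions with values in $L^p(\Omega;\mathcal U)$. The inequalities of Burkholder and Minkowski give $w=\OO(1)$. They also give $z=\OO(M)$ once $\mathcal Q,\mathcal N=\OO(M)$.

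\emph{Step 2.} Let $\mathsf p_s$ be the heat kernel in $y$, and let $q$ be supported in $B_{R_0}$. Suppose that $F(t,y)=\OO(a)$ takes values in $\mathcal U$, and that $F(t,y)\perp F(t,y')$ for $|y-y'|>R_0$. Expanding the square and using $d\ge2$, we get for $s\ge1$
\[
\|\partial^\alpha\mathsf p_s*F\|^2_{L^p(\Omega;\mathcal U)}\le Ca^2\|\partial^\alpha\mathsf p_s\|_{L^2}^2\le Ca^2s^{-1/2-|\alpha|}.
\]
For $s\le1$ the left-hand side is at most $Ca^2$. Since $\int_0^\infty e^{-2\nu s}s^{-1/2}\d s=CM^2$, the stochastic convolution of $F$ with $e^{-\nu s}\mathsf p_s$ is $\OO(aM)$, and its gradient is $\OO(a)$.

Taking $F=\Pi(G\e)$ gives the bounds on $\phi$ and $\nabla\phi$, hence those on $\mathcal Q$, $\mathcal N$ and $z$. Taking $F=\Pi\mathcal N$ shows that the stochastic convolution in $\psi$ is $\OO(M^2)$.

\emph{Step 3.} It remains to bound $\int_0^\infty e^{-\nu s}\mathsf p_s*(\Pi\mathcal Q-\bar c)(t-s)\,\d s$. The part $s\le1$ is $\OO(M)$. Let $Y$ be $\phi(0,0)$ or $w(0,\xi',0)$. We claim that
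\begin{equation}\label{cov}
\int\big|\E[w(t,\xi,y)Y]\big|\,\d y\le Ce^{-ct},\qquad t\ge0,
\end{equation}
uniformly in $\xi,\xi'$. By It\^o's isometry the expectation is an integral over $s>0$ of $q$ against two kernels. Each is a heat kernel in $y$ times a kernel in $\xi$. The kernels in $\xi$ have total variation at most $Ce^{-c(t+s)}$ and $C$, respectively. As $|q|\le C\mathbf 1_{\{|y|\le R_0\}}$, integration in $y$ and $s$ gives \eqref{cov}.

By Wick's formula, the covariance of $\Pi\mathcal Q(t,y)$ and $\Pi\mathcal Q(0,0)$ is an integral, with integrable weights in $\xi,\xi'$, of products of two covariances. For $t\ge0$, one factor of each product is of the form in \eqref{cov}, and the other is at most $CM^2$. So this covariance has $L^1(\d t\,\d y)$-norm at most $CM^2$. By Young's inequality the part $s\ge1$, and each of its derivatives, has variance at most
\[
CM^2\int_1^\infty e^{-2\nu s}s^{-1/2}\,\d s\le CM^4 .
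\]
It belongs to the second Wiener chaos, so all its moments obey the corresponding bound.
\end{proof}

\begin{lem}\label{lem:speed}
We have $\|U'\|_{L^2}^2\,\bar c=h(u_+-u_-)+\Gamma(n)+O(\nu)$.
\end{lem}
\begin{proof}
Since $\int f''(U)(U')^3=0$, we have
\[
\|U'\|_{L^2}^2\,\bar c=h(u_+-u_-)+\tfrac12\int f''(U)U'\,\E(U'\phi+w)^2\,\d\xi .
\]
Write $a=p\cdot n$, $b=|p-an|$ and $G_a=Ge^{ia\xi}$. The spectral representation of $q$ gives
\[
\E(U'\phi+w)^2=\int\hat q(p)\int_0^\infty e^{-2b^2s}\,\big|e^{-\nu s}(\Pi G_a)U'+e^{sA}\Pi^\perp G_a\big|^2\,\d s\,\d p .
\]
The square of the first summand integrates to zero against $f''(U)U'$. In the other terms, replacing $e^{-\nu s}$ by $1$ makes an error of at most $C\nu se^{-cs}$, by \eqref{gap}. What is left is \eqref{Gamma}.
\end{proof}

\subsection{The approximate solution}
Set $\Phi=\eps\phi+\eps^2\psi$ and $U_\Phi=U(\xi+\Phi)$, and define
\[
\tX=U_\Phi+\eps w+\eps^2z .
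\]
Let $\bar f\in C_c^\infty(\R)$ coincide with $f$ near $[u_-,u_+]$.

\begin{lem}\label{lem:res}
We have $\tX-U=\OO(\eps^{5/8})$ and
\[
\d\tX=\big(\Delta\tX+\bar f(\tX)+\eps^2h-\eps^2\bar c\,U'+\mathcal R\big)\d t+\big(\eps g(\tX)\e+\mathcal S\big)\d B,
\]
with $\mathcal R=\OO(\eps^{17/8})$ and $\mathcal S=\OO(\eps^{9/4})$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:est}, $\Phi=\OO(\eps M)$, $\Phi-\eps\phi=\OO(\eps^2M^2)$, and
\[
\tX-U=\eps(U'\phi+w)+\OO(\eps^2M^2).
\]
The quadratic variation of $\Phi$ grows at rate $\dot{[\Phi]}=\eps^2\varkappa+\OO(\eps^3M)$. By It\^o's formula the noise coefficient of $\tX$ is
\[
\eps G\e+\eps^2\mathcal N+(U_\Phi'-U')\big(\eps\Pi(G\e)+\eps^2\Pi\mathcal N\big)
=\eps G\e+\eps^2g'(U)(U'\phi+w)\e+\OO(\eps^3M^2).
\]
This equals $\eps g(\tX)\e+\OO(\eps^3M^2)$, and $\eps^3M^2=\eps^{9/4}$.

Next, $\Delta U_\Phi+\bar f(U_\Phi)=U_\Phi'\Delta\Phi+U_\Phi''|\nabla\Phi|^2$. Hence the drift of $\tX$ minus $\Delta\tX+\bar f(\tX)$ is the sum of
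\begin{align*}
I_1&=-\nu\Phi U_\Phi'=\OO(\eps\nu M),\\
I_2&=\eps^2(\Pi\mathcal Q-\bar c)U_\Phi'+\eps^2\Pi^\perp\mathcal Q=\eps^2(\mathcal Q-\bar c\,U')+\OO(\eps^3M^2),\\
I_3&=U_\Phi''\big(\tfrac12\dot{[\Phi]}-|\nabla\Phi|^2\big)=\eps^2U''\big(\tfrac12\varkappa-|\nabla\phi|^2\big)+\OO(\eps^3M^2),\\
I_4&=f'(U)(\eps w+\eps^2z)-\bar f(\tX)+\bar f(U_\Phi)=-\eps^2f''(U)\big(U'\phi w+\tfrac12w^2\big)+\OO(\eps^3M^2).
\end{align*}
For $I_4$ we expanded $\bar f$ around $U_\Phi$, and then $f'(U_\Phi)$ and $f''(U_\Phi)$ around $U$. The main terms add up to $\eps^2(h-\bar c\,U')$, and $\eps\nu M=\eps^{17/8}$.
\end{proof}

\section{Propagation of fronts}\label{sec:front}
Fix $\delta\in(0,\delta_*/8)$ and set
\[
\theta=u_+-\delta/2,\qquad T=\eps^{-3},\qquad R=\eps^{-4},\qquad \ell_d=2+\sqrt d .
\]

\begin{prop}\label{pr:step}
Let $h\in\R$ and let $\mathcal D$ be a compact set of directions on which $h(u_+-u_-)+\Gamma>0$. For small $\eps$ and each $n\in\mathcal D$ there is an event $E_n$, determined by the increments of $W$ on $[0,T]\times B_R$, with $\sup_n\P(E_n^c)=O(\eps^\infty)$. On $E_n$, every supersolution $X$ on this cylinder has the following properties.
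\begin{enumerate}[label=(\alph*)]
\item If $X(0)\ge\theta$ on $B_R\cap\{x\cdot n\ge\ell_d\}$, then $X(T)\ge\theta$ on $B_{\sqrt d}$.
\item If $X(0)\ge\theta$ on $B_R$, then $X\ge u_+-2\delta$ on $[0,T]\times B_{\sqrt d}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: deterministic ingredients.} By Lemma~\ref{lem:speed} there is $v_0>0$ with $\bar c\ge2v_0$ on $\mathcal D$ for small $\eps$. Let $c_0=c_*/4$. Choose $\xi_0$ such that $|U(\pm\xi)-u_\pm|\le\delta_*/4$ for $\xi\ge\xi_0$, and put
\[
\beta=(2L+3c_0)\big/\min_{|\xi|\le\xi_0}U',\qquad \Lambda=d+2+\beta+5(2L+1).
\]
For $\xi_1$ large there is a smooth $\rho:\R\to[\delta,2]$ with $\rho=\delta$ on $[-\xi_0,\infty)$, $\rho=2$ on $(-\infty,-\xi_1]$, and $|\rho''|+(1+\beta)|\rho'|\le c_0\delta$. Define
\[
\zeta_1=\frac{v_0}\beta\eps^2+e^{-c_0t}\rho(\xi),\qquad \zeta_2=\frac5{1+\exp(R/2-\langle x\rangle-\Lambda t)},\qquad\zeta=\zeta_1+\zeta_2 .
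\]
Let $s(t)$ solve $s'=v_0\eps^2-\beta\delta e^{-c_0t}$ for $t\ge0$, with $s(0)=s_0$ a constant to be chosen. Then $|s'|\le\min(\beta\zeta_1,1+\beta)$. With $\mathcal P=\partial_t-\Delta+s'\partial_\xi$ we have
\begin{equation}\label{Pzeta}
\mathcal P\zeta_1\ge-2c_0\zeta_1,\qquad \mathcal P\zeta_2\ge(2L+1)\zeta_2\quad\text{where }\zeta_2\le4 .
\end{equation}

\emph{Step 2: the barrier.} We work in the frame $x\mapsto x+s(t)n$, taking $s=s_0$ for $t<0$. The translated noise has the same law as $W$ and is a Wiener process in the same filtration. In this step and the next we denote it by $W$ again, and we build $\tX$ from it. For a large constant $K$, let $r$ solve
\[
\d r=(\Delta r-s'\partial_\xi r-Kr)\,\d t+\Big(\eps\big[g(\tX-\zeta+r)-g(\tX)\big]\e-\mathcal S\Big)\d B,\qquad r(0)=0 .
\]
Like $X_k^\pm$, the field $r$ is smooth in space. Put $\uX=\tX-\zeta+r$. Its noise coefficient is exactly $\eps g(\uX)\e$. Back in the fixed frame, $\uX$ is therefore regular for the original noise. Where $\bar f(\tX)=f_k(\tX)$, Lemma~\ref{lem:res} gives $\bb[\uX]=\Delta\uX+f_k(\uX)+\eps^2h-\mathcal E$, with
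\begin{equation}\label{Ecal}
\mathcal E=(\eps^2\bar c-s')U'+f_k(\uX)-f_k(\tX)+\mathcal P\zeta-s'\partial_\xi(\tX-U)+Kr-\mathcal R .
\end{equation}

\emph{Step 3: uniform bounds.} Let $m_p=\sup_{t\le T,\,x}\|r(t,x)\|_{L^p}/\zeta(t,x)$, which is finite. Since $\zeta\ge v_0\eps^2/\beta$, the noise coefficient of $r$ has $L^p$-norm at most $C(\eps^{1/4}+\eps m_p)\zeta$. The function $\ln\zeta$ is Lipschitz in $(t,x)$, uniformly in $\eps$. So, for $K$ large and independent of $\eps$, the mild formulation and Burkholder's inequality give $m_p\le C_p(\eps^{1/4}+\eps m_p)$. Hence $m_p\le C_p\eps^{1/4}$ for small $\eps$.

The fields $\mathcal R$, $\tX-U$, $\partial_\xi(\tX-U)$ and $r/\zeta$ are H\"older continuous of order $1/4$ in $(t,x)$ as maps into $L^p(\Omega)$. The constants are at most $C_p\eps^{-A_0}$, with $A_0$ independent of $p$. For the first three this follows from Lemma~\ref{lem:est} and the equations of the correctors, and for $r$ from the mild formulation. Interpolating with the pointwise bounds, Kolmogorov's criterion controls the supremum on each unit cube with an arbitrarily small loss in the power of $\eps$. A union bound over polynomially many cubes shows that, with probability $1-O(\eps^\infty)$,
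\begin{equation}\label{good}
|\mathcal R|\le\eps^{2.1},\qquad|\tX-U|+|\partial_\xi(\tX-U)|\le\eps^{1/2},\qquad|r|\le\eps^{1/5}\zeta\qquad\text{on }[0,T]\times B_{2R}.
\end{equation}

\emph{Step 4: $\uX$ is a subsolution.} Assume \eqref{good}. Then $\bar f(\tX)=f_k(\tX)$, and $\uX=\tX-\vartheta\zeta$ with $|\vartheta-1|\le\eps^{1/5}$. Where $\zeta_2>4$ we have $\uX<-1$, so suppose $\zeta_2\le4$. By \eqref{fk},
\[
f_k(\uX)\ge f_k(\tX-\vartheta\zeta_1)-2L\zeta_2 .
\]
We claim that
\begin{equation}\label{FMineq}
(\eps^2\bar c-s')U'+f_k(\tX-\vartheta\zeta_1)-f_k(\tX)\ge3c_0\zeta_1 .
\end{equation}
Note that $\eps^2\bar c-s'\ge v_0\eps^2+\beta\delta e^{-c_0t}>0$. If $|\xi|\ge\xi_0$, then $f_k'\le-4c_0$ between $\tX-\vartheta\zeta_1$ and $\tX$, and \eqref{FMineq} follows. If $|\xi|\le\xi_0$, the first term is at least $\beta\zeta_1U'\ge(2L+3c_0)\zeta_1$, and the rest is at least $-2L\zeta_1$. This proves the claim. From \eqref{Pzeta}--\eqref{FMineq} we obtain, for small $\eps$,
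\[
\mathcal E\ge c_0\zeta_1+\zeta_2-\beta\eps^{1/2}\zeta_1-K\eps^{1/5}\zeta-\eps^{2.1}>0 .
\]

\emph{Step 5: comparison.} We have $|s|\le C/\eps$ on $[0,T]$. On the lateral boundary of the fixed cylinder, $\zeta_2>4$ and so $\uX<-1$. At time $0$ we have $\uX<\theta$ everywhere, and $\uX<-1$ where $x\cdot n+s_0\le-\xi_1$. On $[0,T]\times B_{\sqrt d}$ the term $\zeta_2$ is exponentially small.

For (a) take $s_0=-\xi_1-\ell_d$, so that Lemma~\ref{lem:contact} applies. Since $s(T)\to\infty$ as $\eps\to0$, we have $\uX(T)=u_+-o(1)>\theta$ on $B_{\sqrt d}$.

For (b) take $s_0$ so large that, on $[0,T]\times B_{\sqrt d}$, the moving coordinate satisfies $\xi\ge0$ and $U(\xi)\ge u_+-\delta/4$. Then $\uX\ge u_+-2\delta$ there, and Lemma~\ref{lem:contact} applies again.

\emph{Step 6: locality.} Let $\mathcal G$ be the event that the barriers for both values of $s_0$ are regular and satisfy \eqref{good}. It depends on all of the noise. Let $\omega$ be the restriction of $W$ to $[0,T]\times B_R$, and set
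\[
E_n=\{\P(\mathcal G\mid\omega)>0\},
\]
using a regular conditional probability. Then $\P(E_n)\ge\P(\mathcal G)$. For almost every path $\omega$ in $E_n$, some realisation in $\mathcal G$ has restriction $\omega$. It provides two functions $\uX$ that are regular for $\omega$ and have the properties in Steps 4 and 5. Lemma~\ref{lem:contact} is deterministic and involves only $\omega$. So (a) and (b) hold on $E_n$.
\end{proof}

We call \emph{elementary events} the translates of the events $E_n$ by points of $T\Z\times\Z^d$.

\section{Phase coexistence}\label{sec:coex}
We use two known results.

\emph{Toom's theorem} \cite[Theorems 5 and 6]{Toom}, see also \cite{SST}. Let $A_\pm\subset\Z^d$ be finite sets with disjoint convex hulls. Let the sites $(i,j)\in\Z^d\times\Z$ be closed independently with probability $p$, and open otherwise. Set $\sigma_0\equiv1$. Set $\sigma_{j+1}(i)=1$ if $(i,j)$ is open and $\sigma_j\equiv1$ on $i+A_+$ or on $i+A_-$, and $\sigma_{j+1}(i)=0$ otherwise. Then $\sup_j\P(\sigma_j(0)=0)\to0$ as $p\to0$.

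\emph{Domination by product measures} \cite{LSS}. A family of open sites with a fixed range of dependence and marginals close to $1$ dominates an independent family with density close to $1$. As $\sigma$ is increasing in the open sites, Toom's theorem holds for such families too.

\begin{proof}[Proof of Theorem~\ref{th:coex}]
We may assume $\eta<\min(1,u_+-u_-)/2$, so that the two bounds imply $\mu^+\ne\mu^-$. Let $h=h_-+\eta$ and $\delta<\min(\eta,\delta_*/8)$. There is $n$ with $h(u_+-u_-)+\Gamma(\pm n)>0$. Rotate the coordinates so that $n=e_1$, and apply Proposition~\ref{pr:step} with $\mathcal D=\{\pm e_1\}$. Since $\lambda\ge\eps^2h$, the field $X_k^+$ is a supersolution.

Let $\mathsf R(a,b)=\{|x_1|\le a,\ |y|_\infty\le b\}$. Suppose that $X_k^+\ge\theta$ on $\mathsf R(a,b)$ at a time in $T\Z$, with $a\ge R$ and $b\ge2R$. Suppose also that the elementary events hold at the integer points of $\mathsf R(a+2,b)$. Apply (a) with $n=e_1$ at the points with $x_1\le0$, and with $n=-e_1$ at the others. After time $T$ we get
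\begin{equation}\label{slab}
X_k^+\ge\theta\quad\text{on }\mathsf R(a+1,b-2R).
\end{equation}
The same holds for translates of these boxes.

Let $J=\lceil2R\rceil$ and $T_*=JT$. Tile $\R^d$ by translates $Q_i$, $i\in\Z^d$, of $Q_0=\mathsf R(R,RJ)$. Call $(i,j)$ open if all elementary events hold at the times in $[jT_*,(j+1)T_*)$ and at the integer points of the boxes $Q_{i'}$ with $|i'-i|_\infty\le4$. A site is closed with probability $O(\eps^\infty)$. Since $q$ has compact support, the range of dependence is bounded uniformly in $\eps$.

After $J$ applications of \eqref{slab}, the box $\mathsf R(R,3RJ)$ has become a box containing $\mathsf R(3R,RJ)$. Let
\[
A_\pm=\{\pm1\}\times\{-1,0,1\}^{d-1}.
\]
Suppose that $(i,j)$ is open, and that $X_k^+(jT_*)\ge\theta$ on all the boxes indexed by $i+A_+$, or on all those indexed by $i+A_-$. Then $X_k^+((j+1)T_*)\ge\theta$ on $Q_i$. By induction, $\sigma_j(i)=1$ implies $X_k^+(jT_*)\ge\theta$ on $Q_i$. Toom's theorem gives, for small $\eps$,
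\[
\P\big(X_k^+(jT_*)\ge\theta\text{ on }B_1\big)\ge1-\eta\qquad\text{for all $j$ and all large $k$.}
\]
The set $\{v\ge\theta\text{ on }B_1\}$ is closed in $\mathcal X$. Letting $k\to\infty$ and then $j\to\infty$ gives the bound for $\mu^+$.

The process $-X$ solves \eqref{eq} with the data $\Psi(-\,\cdot)$, $g(-\,\cdot)$, $-\lambda$ and $-W$. The front becomes $-U(-\,\cdot)$, and \eqref{gamma} shows that $\Gamma$ changes sign. So $h_\pm$ become $-h_\mp$, and the bound for $\mu^-$ follows.
\end{proof}

\section{Uniqueness of the invariant measure}\label{sec:uniq}
By the symmetry just used, we may assume $\lambda\ge\eps^2h$ with $h=h_++\eta$. Proposition~\ref{pr:step} then applies to all directions.

\subsection{Nucleation}
\begin{lem}\label{lem:seed}
For all $\varrho,\eps>0$ there is an event of positive probability, determined by $W$ on $[0,1]\times B_{2\varrho}$, on which every supersolution with $k$ large enough satisfies $X(1)\ge\theta$ on $B_\varrho$.
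\end{lem}
\begin{proof}
Fix a smooth $Y\le u_+$ on the cylinder, with $Y<-1$ on the parabolic boundary and $Y(1)>\theta$ on $B_\varrho$. Let
\[
C_0=\sup|\partial_tY-\Delta Y|+\eps^2|h|+\eps^2q(0)\sup|gg'|+2 .
\]
Since $f(-1^+)=+\infty$ and $g>0$ on $(-1,1)$, there is $N$ such that $f_k+Ng\ge C_0$ on $[-1,(1+u_+)/2]$ for all large $k$. Let $\omega_0=Nt/\eps$. For a path $\omega\in C([0,1];C^2(B_{2\varrho}))$ put $Y^\omega=\varphi_{\eps(\omega-\omega_0)}(Y)$. This function is regular for $\omega$, and \eqref{drift} gives
\[
\bb[Y^\omega]=\varphi'_{\eps(\omega-\omega_0)}(Y)\,\partial_tY-Ng(Y^\omega)+\tfrac12\eps^2q(0)gg'(Y^\omega).
\]
For $\omega$ close to $\omega_0$, the function $Y^\omega$ satisfies the hypotheses of Lemma~\ref{lem:contact}, and $Y^\omega(1)>\theta$ on $B_\varrho$.

It remains to see that $\omega_0$ lies in the support of $W$. The Cameron--Martin space contains the paths $t\,(q*\chi)$ with $\chi\in C_c^\infty$. The functions $q*\chi$ are dense in $C^2(B_{2\varrho})$. Indeed, $\hat q$ is analytic and not zero, so no non-zero compactly supported distribution annihilates them.
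\end{proof}

\subsection{Growth}
Suppose that a supersolution is at least $\theta$ on a ball of radius $\varrho'\ge R^2$, centred at $0$ say. Let $x$ be an integer point with $|x|\le\varrho'+\ell_d-1$, and let $n=-x/|x|$ (any $n$ if $x=0$). The set $x+(B_R\cap\{\,\cdot\cdot n\ge\ell_d\})$ is contained in the ball. This is clear if $|x|\le\varrho'-R$. Otherwise its points have squared norm at most
\[
(|x|-\ell_d)^2+R^2\le(\varrho'-1)^2+\varrho'\le(\varrho')^2 .
\]
So, if the corresponding elementary events hold, property (a) increases the radius by $1$ in time $T$.

Let $\varrho=R^2$ and redefine $T_*=\lceil2\varrho\rceil T$. For $i\in\Z^d$ set
\[
Q_i=2\varrho i+[-\varrho,\varrho]^d,\qquad \mathsf B_i=2\varrho i+B_{3\sqrt d\varrho}.
\]
Call $(i,j)$ \emph{open} if the elementary events, with directions pointing to $2\varrho i$, hold at all integer points of $2\varrho i+B_{6\sqrt d\varrho}$ and all times in $[jT_*,(j+1)T_*)$. A site is closed with probability $O(\eps^\infty)$. The range of dependence is bounded, and different time layers are independent.

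Call $(i,j)$ \emph{occupied} if $X_k^-(jT_*)\ge\theta$ on $\mathsf B_i$. If $(i,j)$ is open and occupied, then both sites $(i\pm e_1,j+1)$ are occupied. By (b) we also have
\begin{equation}\label{cell}
X_k^-\ge u_+-2\delta\quad\text{on the cell }[jT_*,(j+1)T_*]\times Q_i .
\end{equation}
Call $(i,j)$ a \emph{seed} if the event of Lemma~\ref{lem:seed} for the ball $2\varrho i+B_{6\sqrt d\varrho}$ occurs in the last time unit of layer $j$. This has a probability $p_1=p_1(\eps)>0$. For $j\ge0$ it makes $(i\pm e_1,j+1)$ occupied.

Given a site $(i,j)$, let $\mathsf C_0=\{(i,j)\}$. Let $\mathsf C_{l+1}$ consist of the sites $(i'\pm e_1,j-l-1)$ such that $(i',j-l)\in\mathsf C_l$ is open. Let $\tau$ be the first $l$ with $\mathsf C_l=\emptyset$, and call $(i,j)$ \emph{live} if $\tau=\infty$.

\begin{lem}\label{lem:perc}
\begin{enumerate}[label=(\roman*)]
\item For $j\ge m\ge1$, the probability that $(i,j)$ is live and \eqref{cell} fails is at most $(1-p_1)^m$.
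\item There is $\varsigma=O(\eps^\infty)$ such that, for any $b$ sites in distinct layers, the probability that none of them is live is at most $(2\varsigma)^b$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The set $\mathsf C_l$ is determined by the layers above $j-l$. Given these layers, a non-empty $\mathsf C_l$ contains a seed with probability at least $p_1$. A seed in $\mathsf C_l$ with $1\le l\le m$ makes $(i,j)$ occupied, and a live site is open.

(ii) The sets $\mathsf C_l$ form a cluster of two-dimensional oriented site percolation, and we use the contour estimate of \cite[\S10]{Dur}. If $\tau=l$, the cluster is surrounded by a contour of some length $l'\ge2l$. There are at most $C^{l'}$ such contours. Each forces at least $cl'$ given sites to be closed, and a fixed fraction of these are independent. Hence $\P(\tau=l)\le\varsigma^l$ for all $l\ge1$, with $\varsigma=O(\eps^\infty)$.

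The event $\{\tau=l\}$ depends only on the $l$ layers $j,\dots,j-l+1$. Start with the highest of the $b$ sites and let $l_1$ be its value of $\tau$. Continue with the highest site below these $l_1$ layers, and so on. The events met in this way are independent, and $l_1+l_2+\dots\ge b$. Summing over compositions gives the bound $\sum_{l\ge b}2^{l-1}\varsigma^l\le(2\varsigma)^b$.
\end{proof}

\subsection{Contraction}
\begin{proof}[Proof of Theorem~\ref{th:uniq}]
The difference $D=X_k^+-X_k^-\in[0,2]$ solves
\[
\d D=(\Delta D+aD)\,\d t+\eps\tilde aD\,\d W,
\]
where $a$ and $\tilde a$ are the difference quotients of $f_k$ and $g$. By \eqref{fk}, $a\le L$ everywhere, and $a\le-c_*$ on the cells where \eqref{cell} holds.

Let $t=2mT_*$ with $m\in\mathbb N$. Let $Z$ be an independent Brownian motion with generator $\Delta$, started at $0$. The Feynman--Kac formula reads
\begin{equation}\label{FK}
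D(t,0)=\E^Z\Big[D(t/2,Z_{t/2})\,\exp\Big(\int_{t/2}^ta(s,Z_{t-s})\,\d s\Big)\,\mathcal M^Z\Big].
\end{equation}
Here $\mathcal M^Z$ is the stochastic exponential of $\eps\int_{t/2}^t\tilde a(s,Z_{t-s})\,W(\d s,Z_{t-s})$. The formula holds because both sides, as functions of the final point, solve the same linear mild equation with bounded coefficients. For each fixed path $Z$ we have $\E\,\mathcal M^Z=1$.

Call a path \emph{slow} if the sum of its oscillations over the $m$ layers is at most $\Lambda'mT_*$. The oscillation over one layer has exponential moment at most $e^{CT_*}$. So we can fix $\Lambda'$, independently of $\eps$, such that
\[
\P^Z(\text{not slow})\le e^{-(L+1)mT_*}.
\]

Let $\kappa=c_*/(2c_*+2L)$ and $b=\lceil\kappa m\rceil$. Suppose that some slow path visits the cell of a non-live site in $b$ different layers. There are at most $2^m$ choices for these layers. The successive spatial indices of the cells have total $\ell^1$-increment at most $CmT_*$, which leaves at most $(CT_*/\kappa)^{db}$ choices for them. By Lemma~\ref{lem:perc}(ii), this event has probability at most
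\[
2^m(CT_*/\kappa)^{db}(2\varsigma)^b\le2^{-m}
\]
for small $\eps$, because $T_*$ is polynomial in $1/\eps$.

Let $\Omega_m$ be the event that no such path exists and that \eqref{cell} holds for every live site in the layers $m,\dots,2m-1$ within reach of a slow path. By Lemma~\ref{lem:perc}(i),
\[
\P(\Omega_m^c)\le2^{-m}+C_\eps m^{d+1}(1-p_1)^m .
\]
On $\Omega_m$, every slow path satisfies
\[
\int_{t/2}^ta(s,Z_{t-s})\,\d s\le\big(L\kappa-c_*(1-\kappa)\big)mT_*=-\tfrac12c_*mT_* .
\]
We use \eqref{FK} on $\Omega_m$ and $D\le2$ on its complement. This gives
\[
\E D(2mT_*,0)\le2\P(\Omega_m^c)+2e^{-c_*mT_*/2}+2e^{-mT_*},
\]
uniformly in large $k$. By translation invariance the same bound holds at every point.

Let $k\to\infty$. Since $\E\int(X^+-X^-)(t)\,\varpi$ is non-increasing in $t$, it decays exponentially. Every solution lies between $X^-$ and $X^+$, which proves the stated estimate. Applied to two stationary solutions, the estimate shows that their laws coincide.
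\end{proof}

\section{Anisotropy of the noise-induced force}\label{sec:aniso}
\begin{lem}\label{lem:asym}
There are constants $c_1,c_2$ such that, as $P=(a^2+b^2)^{1/2}\to\infty$,
\[
\gamma(a,b)=\frac{c_1}{P^2}+\frac{c_2}{P^4}+\frac{\mathcal A\,a^2}{2P^6}+O(P^{-5}).
\]
\end{lem}
\begin{proof}
Let $A_a=A+2ia\partial_\xi$, and set
\[
Y(t)=\sum_{j=0}^4\frac{t^j}{j!}A_a^jG,\qquad F(t)=e^{-P^2t}e^{ia\xi}Y(t).
\]
Then $(\partial_t-A+b^2)F=-e^{-P^2t}e^{ia\xi}\,t^4A_a^5G/4!$ and $\|A_a^jG\|_\infty\le CP^j$. Since $e^{tA}$ is uniformly bounded on $L^\infty$, Duhamel's formula gives
\[\sup_{t\ge0}\big\|e^{t(A-b^2)}(Ge^{ia\xi})-F(t)\big\|_\infty\le CP^5\int_0^\infty e^{-P^2s}s^4\,\d s\le CP^{-5}.
\]
We use this in \eqref{gamma} for $t\le1$. For $t\ge1$ we combine it, at time $1$, with \eqref{quad}. The result is
\[
\gamma(a,b)=\frac12\int_0^\infty e^{-2P^2t}\int_\R f''(U)U'\,|Y(t)|^2\,\d\xi\,\d t+O(P^{-5}).
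\]
With primes denoting derivatives in $\xi$,
\[
|Y|^2=G^2+2t\,G\,AG+t^2\big[4a^2\big((G')^2-GG''\big)+O(1)\big]+\sum_{j=3}^8t^j\,O(P^j).
\]
The first two terms give $c_1P^{-2}+c_2P^{-4}$. The error terms give $O(P^{-5})$. Since $\int_0^\infty t^2e^{-2P^2t}\d t=1/(4P^6)$, the remaining term gives
\[
\frac{a^2}{2P^6}\int_\R f''(U)U'\big((G')^2-GG''\big)\,\d\xi .
\]
Finally, $(U')^2=2\Psi(U)$ and $U''=\Psi'(U)$. So $(G')^2-GG''$ is the value at $U$ of $2\Psi\,((g')^2-gg'')-gg'\Psi'$, and the substitution $u=U(\xi)$ turns the integral into $\mathcal A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:aniso}]
The covariance $q_N=q\cos(Nx_1)$ satisfies (A3), with spectral density $\frac12[\hat q(p-Ne_1)+\hat q(p+Ne_1)]$. The function $\hat q$ decreases rapidly and $\gamma$ is bounded. The radial terms in Lemma~\ref{lem:asym} cancel in $\Gamma(e_1)-\Gamma(e_2)$. Hence, for $q_N$,
\[
\Gamma(e_1)-\Gamma(e_2)=\frac{\mathcal A\,q(0)}{2N^4}+O(N^{-5}),
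\]
which is not zero for large $N$.

The map $q\mapsto\Gamma(n)$ is linear, and continuous for the norm $\|\hat q\|_{L^1}$. So the condition $h_-<h_+$ is open. It is also dense: for any $q^0$ satisfying (A3), it holds for $q^0+sq_N$ for all $s>0$ with at most one exception.
\end{proof}

\end{document}
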